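\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\lk}{\mathrm{Lk}}

\title{A two-dimensional CAT(0) group that is not automatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a compact, nonpositively curved, piecewise Euclidean $2$-complex whose fundamental group is not automatic.
This answers the question of whether two-dimensional CAT(0) groups are biautomatic.
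The obstruction is holonomy of infinite order inside flats.
In the other direction, we prove that a group acting geometrically on a CAT(0) complex of Euclidean triangles is biautomatic when all angles are rational multiples of $\pi$.
In particular, CAT(0) triangle-square groups are biautomatic.
\end{abstract}

\tableofcontents

\section*{Introduction}

\subsection*{Context}

A group is automatic if it has a regular language of normal forms in which neighbouring elements are represented by paths that stay close to each other.
It is biautomatic if this also holds for neighbours under left multiplication \cite{ECH}.
The theory was modelled on negative curvature, and one of its oldest problems is to determine how far it extends to nonpositive curvature.

The first results were two-dimensional.
Gersten and Short proved biautomaticity for fundamental groups of compact nonpositively curved $2$-complexes of types $A_1\times A_1$, $A_2$, $B_2$ and $G_2$ \cite{GS1,GS2}.
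Their work was extended to cube complexes \cite{NR}, systolic complexes \cite{JS} and Euclidean buildings \cite{Nos,Swi}.
Two-dimensional Coxeter groups were treated in \cite{MOP}.
Mixing shapes has proved difficult: Levitt and McCammond conjectured biautomaticity for complexes made of equilateral triangles and squares \cite{LMc}, and Kandybo found examples in which the paths they proposed do not work \cite{Kan}.

Leary and Minasyan found the first CAT(0) groups that are not biautomatic \cite{LM}, and Hughes and Valiunas gave another example \cite{HV}.
These constructions use a commensurated free abelian or surface subgroup, and the groups have dimension at least three.
They leave open the two-dimensional question, recorded for instance in \cite{FHT}: is every group that acts geometrically on a CAT(0) piecewise Euclidean $2$-complex biautomatic?

\subsection*{Main results}

The answer is negative, even if one asks only for an automatic structure (see Theorem \ref{t_not}).

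\begin{introtheorem}
\label{t_A}
There is a compact, connected, nonpositively curved, piecewise Euclidean $2$-complex whose fundamental group is not automatic.
\end{introtheorem}

The example uses the angle $\arccos(3/5)$.
Our second result shows that an irrational angle cannot be avoided (see Theorem \ref{t_bi}).

\begin{introtheorem}
\label{t_B}
Let $X$ be a CAT(0) simplicial complex of dimension at most $2$ whose triangles are Euclidean, with all angles in $\pi\Q$.
Every group acting properly and cocompactly on $X$ by simplicial isometries is biautomatic.
\end{introtheorem}

By barycentric subdivision, Theorem \ref{t_B} applies to all CAT(0) complexes of regular Euclidean polygons.
It therefore proves the conjecture of Levitt and McCammond.

The approach has a loose parallel in Bartlett's treatment of mapping tori $F_m\rtimes\langle t\rangle$ with monodromy of finite order \cite{Bar}.
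There, finite order provides an invariant direction, the centre, and what is lost in the quotient by the centre is recovered from an integer, the exponent of $t$.
When the order is infinite, there is no such direction.
A similar contrast appears here, with the monodromy replaced by the holonomy of a $2$-complex, that is, the rotation of directions carried along a chain of faces.
Rational angles provide a finite invariant set of directions.
We then build integer exponents that locate a line as it crosses the faces, so that an automaton can follow it.
If instead a large flat patch recurs in more orientations than the automaton can remember, two of its paths can be spliced into a path that turns where it should go straight.

The main task is to fit such flats into a compact nonpositively curved $2$-complex.
Hierarchical tilings with infinitely many orientations go back to the pinwheel tiling of Conway and Radin \cite{Rad}.
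Marking the edges of a hierarchy is the usual way to obtain matching rules \cite{Goo}, and gluing marked tiles into a complex is as in \cite{AP}.
Kari and Papasoglu obtained nonpositively curved square complexes from deterministic aperiodic tile sets \cite{KP}; see \cite{LO} for other square substitutions.
We need a form of determinism that survives irrational rotations, and we take the same angle as in \cite{LM}.
In Theorem \ref{t_B}, travelling along two adjacent directions in a prescribed order follows \cite{GS2,NS,Nos}.

Section \ref{s_tiling} constructs the tiling and the complex, and Section \ref{s_infinite} proves Theorem \ref{t_A}.
Section \ref{s_finite}, which is independent of these two, proves Theorem \ref{t_B}.

\section{Preliminaries}

\subsection{Automatic structures}

Let $G$ be a group with a word metric $d$, and consider words over a finite alphabet whose letters represent elements of $G$.
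We write $w(t)$ for the element represented by the first $t$ letters of $w$, or by all of $w$ if $t\geq|w|$.
A regular language $L$ that maps onto $G$ is an \emph{automatic structure} if, for some $\kappa$,
\begin{equation}
\label{e_ft}
d(w(t),w'(t))\leq\kappa\,(d(w,w')+1)\qquad\text{for all } w,w'\in L \text{ and } t\geq0.
\end{equation}
It is \emph{biautomatic} if moreover $d(g\,w(t),w'(t))\leq\kappa\,(d(g,1)+d(gw,w')+1)$ for all $g\in G$.
If $G$ acts geometrically on a geodesic space, these distances may be measured in an orbit.

\begin{lem}
\label{l_prefix}
An automatic group has a prefix-closed automatic structure $L$, and a constant $c_0$, such that each $g$ is represented by words of $L$ of every length at least $c_0(d(1,g)+1)$.
\end{lem}

\begin{proof}
In any automatic structure $L_0$, each element has a representative of linearly bounded length \cite[Lemma 2.3.9]{ECH}.
Add a letter $e$ representing the identity, and let $L$ be the set of prefixes of words of $L_0e^*$.
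It is regular, and each of its words extends to a word of $L_0e^*$ by boundedly many letters.
So \eqref{e_ft} persists with a larger constant.
\end{proof}

\subsection{Links and flats}

A finite piecewise Euclidean $2$-complex is nonpositively curved if and only if every embedded cycle in the link of a vertex has length at least $2\pi$.
Its universal cover is then CAT(0), and a local isometry from a convex Euclidean polygon lifts to an isometric embedding \cite[Chapters II.4 and II.5]{BH}.

\begin{lem}
\label{l_cover}
Let $P$ be a convex Euclidean polygon, isometrically embedded in a locally finite CAT(0) piecewise Euclidean $2$-complex $X$.
Let $F$ be a continuous map from a closed disc $B$ to $X$, and let $\beta\colon\partial B\to P$ be a loop with $d(F,\beta)\leq r$ on $\partial B$.
If $p\in P$ is at distance more than $r$ from $\beta$, and $\beta$ has non-zero winding number around $p$, then $p\in F(B)$.
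\end{lem}

\begin{proof}
Suppose not.
Since $F(B)$ is closed, we may move $p$ slightly so that it lies in an open $2$-cell, and $P$ is then a neighbourhood of $p$ in $X$.
Contractibility and excision give
$$H_1(P-p)\cong H_2(P,P-p)\cong H_2(X,X-p)\cong H_1(X-p).$$
So $\beta$ is essential in $X-p$.
But the geodesic homotopy from $\beta$ to $F|_{\partial B}$ avoids $p$, and so does $F$.
\end{proof}

\section{A deterministic tiling}
\label{s_tiling}

In this section we define tiled squares $\Sigma_m$ of side $10^m$.
We then map all of them, away from their boundaries, into a single compact nonpositively curved complex (Proposition \ref{p_complex}).
A \emph{congruence} is an orientation-preserving isometry that respects all markings.

\subsection{The subdivision rule}

Let $\alpha=2\arctan(1/2)$.
Since $2\cos\alpha=6/5$ is not an algebraic integer, $\alpha\notin\pi\Q$.
The \emph{kite of size $k$} is the union of a right triangle with legs $k$ and $2k$ and its mirror image in the hypotenuse.
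Its angles are $\alpha$, $\pi/2$, $\pi-\alpha$, $\pi/2$.

Our tiles are convex polygons whose sides are divided into \emph{short} edges, of length $1$, and \emph{long} edges, of length $2$.
The angle at a vertex may thus be $\pi$.
There are seven shapes.
\begin{itemize}
\item $S$ is the unit square with one distinguished corner, and $K$ is the kite of size $1$. All their edges are short.
\item $R$ is a $2\times1$ rectangle with exactly one long edge.
\item The \emph{corner tile} $C_\phi$ has exactly two long edges, which meet at a vertex of angle $\phi$ called its \emph{apex}. For $\phi=\alpha,\ \pi/2,\ \pi-\alpha,\ \pi$, it is respectively a kite of size $1$, a $2\times2$ square, a kite of size $2$, and a $4\times1$ rectangle.
\end{itemize}
No tile has a non-trivial self-congruence.

\begin{lem}
\label{l_rule}
For each shape $A$, the dilated polygon $10A$ has an edge-to-edge tiling $\sigma(A)$ with the following properties.
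\begin{enumerate}
\item Boundary edges are long, and interior edges are short.
\item Each vertex of $10A$, of angle $\phi$, is the apex of a tile $C_\phi$. The other tiles meeting the boundary have shape $R$.
\item Every other boundary vertex lies on exactly one interior edge, called a \emph{spoke}. A spoke is orthogonal to the boundary, and its other end is an interior vertex.
\item There is a tile of shape $S$. In $\sigma(S)$, there is one whose sides are parallel to those of $10S$, and one whose sides are turned by $\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
If $A$ is a rectangle, place the corner tiles, complete the boundary with tiles $R$, and fill the rest with unit squares.

If $A$ is a kite, then $10A$ is the double of the triangle with vertices $(0,0)$, $(2M,0)$, $(2M,M)$, where $M\in\{10,20\}$.
Along the hypotenuse, cut off the triangles with vertices
$$(2i,i),\ (2i+2,i),\ (2i+2,i+1)\qquad(0\leq i\leq M-3),$$
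and the triangle with vertices $(2M-4,M-2)$, $(2M,M-2)$, $(2M,M)$.
Their doubles are, in order, a tile $C_\alpha$, tiles $K$, and a tile $C_{\pi-\alpha}$.
What remains of each half is a staircase of unit squares.
In it, place the tiles $C_{\pi/2}$, $C_\pi$ and $R$ along the two legs, and keep the other unit squares.

Finally, in $\sigma(S)$ replace the block $[3,6]^2$ by the patch of Figure \ref{f_block}.
It is obtained from $[0,3]^2$ by inscribing the square with vertices $(1,0)$, $(3,1)$, $(2,3)$, $(0,2)$, and reflecting the four outer triangles in their hypotenuses.
This gives four tiles $K$ around a unit square turned by $\alpha$.
In every $\sigma(A)$, the distinguished corners of the tiles $S$ are chosen once and for all.
\end{proof}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.1]
\fill[gray!25] (2.2,1.6)--(1.4,2.2)--(0.8,1.4)--(1.6,0.8)--cycle;
\draw (0,0) rectangle (3,3);
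\draw (1,0)--(2.2,1.6) (3,1)--(1.4,2.2) (2,3)--(0.8,1.4) (0,2)--(1.6,0.8);
\draw[dotted] (1,0)--(3,1)--(2,3)--(0,2)--cycle;
\foreach \x/\y in {0/0,1/0,2/0,3/0,3/1,3/2,3/3,2/3,1/3,0/3,0/2,0/1,2.2/1.6,1.4/2.2,0.8/1.4,1.6/0.8}
  \fill (\x,\y) circle (1.2pt);
\end{tikzpicture}
\caption{Four kites and a turned square fill a $3\times3$ block.}
\label{f_block}
\end{figure}

Adjacent tiles divide their common edge in the same way, so $\sigma$ can be iterated.
Set $\Sigma_m=\sigma^m(S)$.
The \emph{tiles of level $i$} of $\Sigma_m$ are the tiles of $\Sigma_{m-i}$ dilated by $10^i$.
They have diameter at most $5\cdot10^i$.
Those of shape $S$ are the \emph{squares of level $i$}.
Property 4 and induction give the following.

\begin{lem}
\label{l_turn}
If $1\leq k\leq i$, every tile of level $i$ contains $k$ squares of level $i-k$ whose sides have directions $\beta,\beta+\alpha,\dots,\beta+(k-1)\alpha$ modulo $\pi/2$, for some $\beta$.
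\end{lem}

\subsection{Labels and determinism}

We declare each vertex to be either \emph{rigid} or a \emph{crossing}, and give each edge an \emph{index} in $\Z/3\Z$.
In $\Sigma_0$, all vertices are rigid and all indices are $0$.
When $A$ is replaced by $\sigma(A)$, the rules are as follows.
\begin{itemize}
\item Old vertices keep their nature, new boundary vertices are crossings, and interior vertices are rigid.
\item A boundary edge inherits the index of the edge of $A$ that contains it. A spoke ending on an edge of index $j$ has index $j+1$. All other edges have index $0$.
\end{itemize}
The \emph{type} of a tile is its congruence class with these markings.
There are finitely many types, and all tiles of shape $S$ have the same type.

The \emph{corner data} of a tile at a vertex are its angle, the nature of the vertex, and the ordered pair of indices of its two edges there.
Subdivision adds no edge at an existing vertex and does not change the corner data at that vertex.
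In $\sigma(A)$, the type of a corner tile is determined by the corner data at its apex, and the type of a tile $R$ by the index of its long edge.

A \emph{wall} is an interior edge of some $\sigma(A)$ arising in the construction, followed through all later subdivisions.
Orient the interior edges of each $\sigma(A)$ once and for all.
The \emph{colour} of a wall is the type of $A$ together with the position of this edge in $\sigma(A)$.
Each interior edge of $\Sigma_m$ lies in a unique wall, from which it takes its colour and orientation.
It is the whole wall exactly when it is short.

At an interior rigid vertex, all incident walls end, and all were created in the same $\sigma(A)$.
At an interior crossing there are four right angles: one wall, of some index $j$, passes through, and two walls of index $j+1$ end.
Since $1\neq-1$ in $\Z/3\Z$, the indices of two consecutive edges tell us which wall passes through.

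\begin{lem}
\label{l_neighbour}
Let $e$ be an interior edge of $\Sigma_m$ between tiles $A$ and $A'$.
The colour of $e$, the type of $A$, and the position of the oriented edge $e$ in $A$ determine the type of $A'$ and the position of $e$ in $A'$, independently of $m$.
\end{lem}

\begin{proof}
Let $c$ be the wall containing $e$, created in $\sigma(B)$.
If $e$ is short, then $A'$ is a tile of $\sigma(B)$ and is read from the colour.

Suppose $e$ is long.
Then it lies in an edge $E$ of the previous stage.
The tiles $A$ and $A'$ are both corner tiles if $e$ contains an end of $E$, and otherwise both have shape $R$.
In the second case, the index of $e$ determines $A'$.

In the first case they have a common apex $v$, and we must recover the corner data of $A'$ at $v$.
Those of $A$ tell us whether $c$ passes through $v$.
If it does, the corner data of $A'$ are the mirror image of those of $A$.
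If $c$ ends at $v$, they are the corner data in $\sigma(B)$ at that end and on that side of $c$, so they are read from the colour.
\end{proof}

The \emph{label} of an interior edge consists of its colour, the types of the tiles on its left and right, and its positions in them.
The \emph{star} of an interior vertex is the congruence class of the union of the labelled oriented edges at that vertex.
Over all $m$, there are finitely many labels and stars.
A star has no non-trivial self-congruence: at a rigid vertex the colours are distinct, and at a crossing the wall passing through is oriented.

\begin{prop}
\label{p_det}
The star of a rigid vertex is determined by any one of its labelled edges, with the relevant end specified.
The star of a crossing is determined in the same way by any two consecutive labelled edges.
\end{prop}

\begin{proof}
Let $v$ be rigid, created in the interior of $\sigma(A)$.
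One colour gives the type of $A$ and the position of $v$, hence all colours and corner data at $v$.
If the given edge is short, $v$ was created at the last stage, and the tiles around it are those of $\sigma(A)$.
If it is long, they are corner tiles with apex $v$, determined by the corner data.

Let $v$ be a crossing.
It was created on an edge $e$ between tiles $A$ and $A'$ of an earlier stage.
The indices tell us which given edge lies in $e$ and which lies in a spoke, say of $\sigma(A)$.
The first gives the colour and orientation of $e$.
The second gives the type of $A$ and the position of $v$ on its boundary.
Lemma \ref{l_neighbour} now gives $A'$, hence the colour of the opposite spoke.
If the given edge in the spoke is short, the four tiles at $v$ belong to $\sigma(A)$ and $\sigma(A')$.
Otherwise they are corner tiles with apex $v$.
In both cases all four labels are determined.
\end{proof}

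\subsection{The complex}

For a square $Q$ of side at least $10$, let $Q^\circ$ be the set of its points at distance at least $1$ from $\partial Q$.

\begin{prop}
\label{p_complex}
There is a compact, connected, nonpositively curved, piecewise Euclidean $2$-complex $Y$, with local isometries $\psi_m\colon\Sigma_m^\circ\to Y$ for $m\geq1$, such that the following holds.
If $Q$ is a square of level $i\geq1$ in $\Sigma_m$ and $\eta\colon\Sigma_i\to Q$ is the congruence, then $\psi_m\circ\eta=\psi_i$ on $\Sigma_i^\circ$.
\end{prop}

\begin{proof}
We cut the tilings into pieces of three kinds.
The \emph{core} of a tile is the set of its points at distance at least $1/10$ from its boundary.
The \emph{strip} of an edge is the rectangle of width $2/10$ centred on it, which stops at distance $1/10$ from an end that is a crossing and at distance $1/4$ from an end that is rigid.
Every angle of a tile is at least $\alpha$, and $\frac1{10}\cot(\alpha/2)<\frac14$.
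So the two sides of the strip parallel to the edge lie in the boundaries of the adjacent cores.
Its other two sides are its \emph{ends}.
The polygon left around an interior vertex is its \emph{junction}.
At a crossing, the junction is a square bounded by four ends of strips.
At a rigid vertex, it is bounded alternately by ends of strips and by arcs in the boundaries of cores.

To build $Y$, take the disjoint union of one core for each type that occurs.
Attach one strip for each label, along its two sides, to the cores named in the label.
Then attach one junction for each star, along its whole boundary.
The junctions need not be convex, but triangulating them does not change the links as metric spaces.

Every vertex of $Y$ lies on exactly one core.
Three cases arise.

\paragraph{A corner of a core, near a crossing.}
The core contributes an arc of length $\pi/2$ between two points $h_1,h_2$ of the link.
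Each strip attached along the side $h_i$ contributes an arc of length $\pi/2$ from $h_i$ to a point of its own, and we let $E_i$ be the set of these points.
Junctions contribute arcs of length $\pi/2$ from $E_1$ to $E_2$.
By Proposition \ref{p_det}, no two of these have the same ends.
The link is therefore a simple graph, bipartite with parts $\{h_1\}\cup E_2$ and $\{h_2\}\cup E_1$.
Every cycle has at least four arcs.

\paragraph{A point where a strip meets the junction of a rigid vertex.}
The core contributes an arc of length $\pi$ from $h_1$ to $h_2$.
Each strip contributes an arc of length $\pi/2$ from $h_1$ to a point of its own.
By Proposition \ref{p_det}, at most one junction continues it to $h_2$, by an arc of length $\pi/2$.
Every cycle consists of two paths of length $\pi$.

\paragraph{A corner of a core, near a rigid vertex.}
The link has two vertices.
They are joined by one arc of length $\phi\leq\pi$, from the core, and by arcs of length $2\pi-\phi$, from junctions.
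Every cycle has length at least $2\pi$.

\medskip
Thus $Y$ is nonpositively curved.
Let $\psi_m$ send each piece to its copy in $Y$.
Adjacent pieces are of different kinds, so the circle of directions at a point maps to a locally injective loop of length $2\pi$ in the link.
In a graph with no cycle shorter than $2\pi$, such a loop is isometrically embedded.
Hence $\psi_m$ is a local isometry.

The types, labels and stars inside a square of level $i$ depend only on its own subdivision, since all tiles $S$ have the same type.
This gives $\psi_m\circ\eta=\psi_i$.
Finally, $\Sigma_{m+1}^\circ$ contains a copy of $\Sigma_m$.
So $\psi_m$ is onto for large $m$, and $Y$ is connected.
\end{proof}

\section{Holonomy of infinite order}
\label{s_infinite}

We can now prove Theorem \ref{t_A}.

\begin{theorem}
\label{t_not}
Let $Y$ be the complex of Proposition \ref{p_complex}.
The group $G=\pi_1(Y)$ is not automatic.
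\end{theorem}

Let $X$ be the universal cover of $Y$, with a base point $o$.
Suppose that $G$ is automatic.
Take $L$ as in Lemma \ref{l_prefix}, and a deterministic automaton accepting it.
We first find a large flat region crossed by almost parallel paths of $L$, then splice two of them.

\subsection{Almost parallel paths}

Let $D=10^m-2$.
Lift $\psi_m$ to an isometric embedding, so that its image $P\cong[0,D]^2$ has a corner within $\operatorname{diam}Y$ of $o$.
Parametrize $\partial P$ by arc length $s\in[0,4D]$.
For each integer $s$, choose $w_s\in L$ such that $w_so$ is within $\operatorname{diam}Y$ of the point with parameter $s$.
We take $w_0=w_{4D}$.
By Lemma \ref{l_prefix}, we may give all these words the same length $cD$, where the integer $c$ does not depend on $m$.

Set $F(s,t)=w_s(t)o$ at integer points.
Extend $F$ to $[0,4D]\times[0,cD]$ by geodesic interpolation, first in $s$ and then in $t$.
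By \eqref{e_ft} and convexity of the metric, $F$ is $r$-Lipschitz for some $r$ independent of $m$.

\begin{lem}
\label{l_affine}
There is an invertible linear map $\Lambda$ of $\R^2$ with the following property.
For every $\varepsilon>0$, there are an integer $m$, a disc $B$ of arbitrarily large radius $\rho$ in the domain of $F$, and an affine map $\Phi\colon B\to P$ with linear part $\Lambda$, such that $d(F,\Phi)\leq\varepsilon\rho$ on $B$.
\end{lem}

\begin{proof}
Let $\mathrm{pr}\colon X\to P$ be the nearest point projection.
On $W=[0,4]\times[0,c]$, consider
$$f_m(z)=\tfrac1D\,\mathrm{pr}(F(Dz))\in[0,1]^2,\qquad h_m(z)=\tfrac1D\,d(F(Dz),P).$$
These maps are $r$-Lipschitz.
Along a subsequence, they converge uniformly to Lipschitz maps $f$ and $h$.

The map $F$ is constant for $t=0$ and agrees on the sides $s=0$ and $s=4D$.
It therefore defines a disc whose boundary is uniformly close to $\partial P$.
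By Lemma \ref{l_cover}, its image contains every point of $P$ outside a bounded neighbourhood of $\partial P$.
Hence $f$ maps $h^{-1}(0)$ onto $[0,1]^2$.

By Rademacher's theorem, $f$ and $h$ are differentiable outside a null set, and the image of a null set under $f$ is null.
By the area formula, the image of the set where $df$ is singular is also null (see \cite[Chapter 3]{EG} for both).
So there is an interior point $z_0$ of $W$ where $h$ vanishes, both maps are differentiable, and $\Lambda=df(z_0)$ is invertible.
Then $f(z_0)$ is interior to $[0,1]^2$, and $dh(z_0)=0$ because $h\geq0$.

Let $B$ have centre $Dz_0$ and radius $\rho=\delta D$, and set $\Phi(z)=D\cdot f(z_0)+\Lambda(z-Dz_0)$.
The estimate holds if we first take $\delta$ small, then $m$ large in the subsequence.
\end{proof}

\subsection{Splicing}

\begin{proof}[Proof of Theorem \ref{t_not}]
Let $b$ be an upper bound, over all $p\in X$, for the number of $g\in G$ with $d(go,p)\leq r$.
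Fix $k$ greater than $b$ times the number of states.
Let $\Theta$ be the set of rotations through angles $j\alpha+l\pi/2$, with $0<|j|<k$ and $l\in\Z$.
It is finite and does not contain the identity.

Take $\Lambda$ from Lemma \ref{l_affine} and set $u=\Lambda(0,1)\neq0$.
Apply the lemma with $\varepsilon$ small and $\rho\geq1/\varepsilon$.
Below, $a_1,a_2,a_3$ are positive constants, and $x\approx y$ means that $d(x,y)=O(\varepsilon\rho)$.
All these constants, explicit or implied, are independent of $\varepsilon$.

Let $B'$ be the disc concentric with $B$ of radius $\rho/2$, and let $q$ be the image of its centre under $\Phi$.
Then $\Phi(B')$ contains the disc of radius $2a_1\rho$ about $q$, where $a_1$ depends only on $\Lambda$.
Take $i$ maximal with $5\cdot10^i\leq a_1\rho$, and apply Lemma \ref{l_turn} to a tile of level $i$ containing $q$.
We obtain squares $Q_1,\dots,Q_k$ of the same level, of side at least $a_2\rho$, within $a_1\rho$ of $q$.
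The congruence between any two of them has its linear part in $\Theta$.

Let $p_\mu$ be the centre of $Q_\mu$.
By Proposition \ref{p_complex}, the squares $Q_\mu^\circ\subset X$ are lifts of the same map to $Y$.
So there are $g_\mu\in G$ restricting to the congruences $Q_1^\circ\to Q_\mu^\circ$.

If $\varepsilon<a_1$, Lemma \ref{l_cover} shows that $p_\mu\in F(B')$.
Choose an integer point $(s_\mu,t_\mu)$ within distance $1$ of $B'$ such that $d(F(s_\mu,t_\mu),p_\mu)\leq r$.
The elements $g_\mu^{-1}w_{s_\mu}(t_\mu)$ send $o$ within $r$ of $p_1$, so they take at most $b$ values.
By the choice of $k$, there are $\mu\neq\nu$ for which these elements are equal, and for which the automaton is in the same state after $t_\mu$ letters of $w_{s_\mu}$ as after $t_\nu$ letters of $w_{s_\nu}$.
Set $g=g_\mu g_\nu^{-1}$, and let $\vartheta\in\Theta$ be its linear part on $Q_\nu^\circ$.

Let $\ell=\lfloor a_3\rho\rfloor$, where $a_3$ is small enough that
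$$\ell\leq\rho/4,\qquad \ell\,\|\Lambda^{-1}\|\,|u|\leq\rho/4,\qquad \ell\,|u|\leq a_2\rho/4.$$
Let $w$ consist of the first $t_\mu$ letters of $w_{s_\mu}$, followed by the letters of $w_{s_\nu}$ in positions $t_\nu+1,\dots,t_\nu+\ell$.
Since the states agree and $L$ is prefix-closed, $w\in L$.
As $p_\nu+\ell u\in Q_\nu^\circ$, we have
$$wo=g\,F(s_\nu,t_\nu+\ell)\approx g\,(p_\nu+\ell u)=p_\mu+\ell\,\vartheta u.$$

Now let $(s,t)$ be an integer point nearest to $(s_\mu,t_\mu)+\ell\Lambda^{-1}\vartheta u$, and set $t'=\min(t,t_\mu)$.
Both $(s,t)$ and $(s,t')$ lie in $B$.
The prefix $w'$ of $w_s$ of length $t$ belongs to $L$, and
$$w'o\approx\Phi(s,t)\approx p_\mu+\ell\,\vartheta u\approx wo.$$
Applying \eqref{e_ft} to $w$ and $w'$ at time $t_\mu$ gives $p_\mu\approx\Phi(s,t')$.
Since $\Phi(s,t)-\Phi(s,t')=(t-t')u$, it follows that
$$|\ell\,\vartheta u-(t-t')u|=O(\varepsilon\rho).$$
So $\vartheta u$ is at distance $O(\varepsilon)$ from the ray $\R_{\geq0}u$.
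For small $\varepsilon$ this is impossible, because $\Theta$ is a finite set of non-trivial rotations.
\end{proof}

\begin{rem}
Automaticity is a commensurability invariant \cite[Theorem 4.1.4]{ECH}.
By \cite{NR,JS}, no finite index subgroup of $G$ acts geometrically on a CAT(0) cube complex or on a systolic complex.
\end{rem}

\section{Holonomy of finite order}
\label{s_finite}

We turn to Theorem \ref{t_B}, with new notation.

\begin{theorem}
\label{t_bi}
Let $G$ act properly and cocompactly, by simplicial isometries, on a CAT(0) simplicial complex $X$ of dimension at most $2$ whose triangles are Euclidean with angles in $\pi\Q$.
Then $G$ is biautomatic.
\end{theorem}

We will define paths by a local condition and show that any two points are joined by exactly one of them.
Integer exponents will confine the paths between vertices to a locally finite graph.

\subsection{Directions and exponents}

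Fix $N\geq2$ such that all angles are multiples of $2\theta$, where $\theta=\pi/(2N)$.
In the plane of a triangle, $4N$ directions make an angle with the sides that is a multiple of $\theta$.
Call such a direction \emph{even} or \emph{odd} according to the parity of this multiple.
These directions cut the plane into $4N$ \emph{cones}.
For a cone $C$, let $p_C$ be the scalar product with its unit bisector.

If $C$ lies between the angles $j\theta$ and $(j+1)\theta$ from an oriented side $e$, with $0\leq j<2N$, then
\begin{equation}
\label{e_p}
p_C(e)=c(e,j),
\end{equation}
where $c(e,j)=|e|\cos((j+\frac12)\theta)$.
These numbers depend only on $j$ and on the orbit of the unoriented edge $e$.
They satisfy $c(e,2N-1-j)=-c(e,j)$ and, for each cone of each triangle, an equation saying that $p_C$ sums to zero around the boundary.
This is a finite homogeneous linear system with integer coefficients, so its rational solutions are dense in its real solutions.

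Replace $c$ by a nearby rational solution, and redefine the linear forms $p_C$ by \eqref{e_p}.
We still have $p_{-C}=-p_C$.
For adjacent cones $C,C'$, the kernel of $\lambda=p_C-p_{C'}$ is a line close to the direction between them.
We move that direction onto this line, and call $\pm\lambda$ its \emph{exponent}.
Cyclic order and opposite pairs are preserved, and by \eqref{e_p} the directions of the sides do not move.
Finally, multiply $c$ by a common denominator, so that all exponents take integer values on the sides.

A \emph{leaf} is a segment of a triangle in one of its $4N$ directions, or a segment of an edge of $X$, which counts as even.
Its \emph{length} is its increment under $p_C$, for either cone $C$ adjacent to its direction.
On an edge in no triangle we use a multiple of arc length, of total $1$.
Lengths are uniformly comparable to Euclidean lengths.

For $z\in X$, let $\lk(z)$ be the graph whose vertices are the germs of leaves at $z$, and whose edges are the \emph{sectors} between consecutive germs.
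Write $\angle$ for its combinatorial distance, which may be infinite, and $s(\xi)\in\{0,1\}$ for the parity of a germ $\xi$.
This graph is bipartite by parity.
With edges of length $\theta$ it is isometric to the original link, so its cycles have at least $4N$ edges.

A path $\xi_0,\dots,\xi_r$ without backtracking in $\lk(z)$ defines a \emph{fan}, made of its sectors near $z$ glued in order.
In the sector $[\xi_i,\xi_{i+1}]$, number the directions cyclically by $\Z/4N\Z$, so that $\xi_i$ and $\xi_{i+1}$ have numbers $i$ and $i+1$.
We will use three immediate facts.
\begin{enumerate}
\item[(F1)] By \eqref{e_p}, the forms $p_C$ of the cones between $k$ and $k+1$ fit together into a continuous function on the fan. So do the exponents of the directions numbered $k$.
\item[(F2)] Away from $z$, a path passing from a leaf numbered $k$ to one numbered $k'$ makes the angle $2N-|k-k'|$, where $|\cdot|$ is the distance to $0$ in $\Z/4N\Z$.
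\item[(F3)] A path of constant number $k$, crossing the rays in increasing order, comes in parallel to $\xi_{k-2N}$, crosses the $\xi_j$ with $k-2N<j<k$, and leaves parallel to $\xi_k$, as far as these rays belong to the fan.
\end{enumerate}

\subsection{Normal paths}

\begin{defi}
A germ $u$ at a point may \emph{follow} a path arriving there with backward germ $v$ if
\begin{equation}
\label{e_normal}
\angle(v,u)\geq2N+s(v)-s(u).
\end{equation}
A finite concatenation of leaves is \emph{normal} if this holds at each of its interior points.
Constant paths are normal.
\end{defi}

By parity, if \eqref{e_normal} fails then it fails by at least $2$.
At a point that is not a vertex of $X$, the link is a pair of points or has diameter $2N$.
There, a normal path either goes \emph{straight}, keeping its parity, or \emph{bends} from an even leaf to an odd leaf with angle $2N-1$.
So it bends at most once between consecutive vertices of $X$.

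Reversing a normal path exchanges the roles of even and odd.
The proofs of the next three lemmas remain valid after this exchange.

\begin{lem}
\label{l_unique}
Two points are joined by at most one normal path, and normal paths are injective.
\end{lem}

\begin{proof}
Otherwise there is an embedded loop formed either by one normal path, or by two with the same start and the same end.
Subdivide the triangles along the chords containing its leaves, and fill the loop by a reduced disc diagram.
Measure each corner by its number of sectors.
A cell with $n$ corners has angle sum $2N(n-2)$.
The link of an interior vertex maps to a loop without backtracking, so its total angle is at least $4N$.
Euler's formula then gives
$$\sum_{z\text{ on the boundary}}(2N-a_z)\geq4N,$$
where $a_z$ is the total angle at $z$.
This angle is at least the distance in the link between the two boundary germs.

By \eqref{e_normal}, the interior points of a normal path contribute at most the parity of its last leaf minus the parity of its first.
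For one path, the sum is thus at most $2N+1<4N$.
For two paths, let $u,u'$ be their initial germs at $x$, and $v,v'$ their backward germs at $y$.
Distinct germs of equal parity are at distance at least $2$, so
$$a_x+s(u)+s(u')\geq2,\qquad a_y-s(v)-s(v')\geq0.$$
The sum is then at most $4N-2$, a contradiction.
\end{proof}

\begin{lem}
\label{l_open}
There is a constant $\kappa$ with the following property.
If $\gamma$ is a normal path from $x$ to $y$, every $y'$ close enough to $y$ is the end of a normal path $\gamma'$ from $x$.
Their Hausdorff distance and the difference of their lengths are at most $\kappa\,d(y,y')$.
\end{lem}

\begin{proof}
If $y'$ lies on $\gamma$, or on a germ that may follow $\gamma$, we shorten or extend $\gamma$.
If $y'$ lies in a sector whose even side may follow $\gamma$, we continue along that side and bend.
The odd side of such a sector may also follow $\gamma$.
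These constructions cover the case where $\gamma$ is constant.

In the remaining case, let $v$ be the backward germ at $y$.
The point $y'$ lies in a sector whose even side is at distance at most $2N+s(v)-2$ from $v$.
So it lies in the last sector of a geodesic $v=\xi_0,\dots,\xi_r$ with $r\leq2N+s(v)-1$.
If equality holds then $\xi_r$ may follow $\gamma$, so $y'$ is not on $\xi_r$.

If $v$ is even, trace backwards from $y'$ the path numbered $2N-1$.
By (F3) it reaches $\xi_0$, and by (F2) it forms a bend with $\gamma$ there.
This gives $\gamma'$.

If $v$ is odd, trace backwards from $y'$ the path numbered $2N$.
By (F3) it becomes parallel to the last leaf of $\gamma$, and we continue it backwards alongside $\gamma$.
Suppose it arrives near the initial point $z$ of an odd leaf of $\gamma$, with germ $\eta_0$, in a sector $[\eta_0,\eta_1]$.
It then meets the even ray $\eta_1$.
If $z=x$, or if $\eta_1$ may follow the part of $\gamma$ ending at $z$, we obtain $\gamma'$ by leaving $\gamma$ along $\eta_1$ and bending onto the parallel path.

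Otherwise, the backward germ $v'$ of $\gamma$ at $z$ satisfies
$$\angle(v',\eta_1)\leq2N+s(v')-2,\qquad\angle(v',\eta_0)\geq2N+s(v')-1.$$
So $\eta_0,\eta_1$ extends to a geodesic of length $2N+s(v')-1$ ending at $v'$, and we continue through its fan.
If $v'$ is even, the path meets $\gamma$ on the ray $v'$ and forms a bend, which gives $\gamma'$.
If $v'$ is odd, it emerges parallel to the previous leaf, and we repeat.
There are finitely many steps, all valid when $y'$ is close enough to $y$.

By (F1), the exponent of the odd direction defines a function on the thin strip between the two paths.
It is zero on $\gamma$ and constant on the parallel path.
As there are finitely many shapes of sector, the strip and its two ends have width $O(d(y,y'))$, with a constant independent of $\gamma$.
Likewise, the form $p_C$ of the adjacent cone defines a function on the strip, whose increments along the two paths are their lengths.
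The lengths therefore differ only by contributions from the ends.
The same estimates are immediate in the earlier cases.
\end{proof}

\begin{lem}
\label{l_closed}
If normal paths $\gamma_n$ from $x$ have bounded length and their ends converge to $y$, then there is a normal path from $x$ to $y$.
\end{lem}

\begin{proof}
The paths are injective and lie in a finite subcomplex, so they have boundedly many vertices and bends.
By (F3), a straight path crosses fewer than $2N$ edges while passing near a vertex.
Hence the $\gamma_n$ have boundedly many leaves.
Along a subsequence, corresponding leaves lie in the same simplex, have the same direction, and converge.
Let $\gamma$ be the concatenation of the limits that are not points.

We check \eqref{e_normal} at a point $z$ where two leaves of $\gamma$ meet, with germs $v$ and $u$.
Let $\delta_n$ be the corresponding part of $\gamma_n$ in a small ball about $z$.

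Suppose that infinitely many $\delta_n$ pass through $z$, with germs $v'$ and $u'$.
A normal path leaving $z$ stays on its ray until it bends, and is then parallel to an adjacent ray.
So $\angle(u,u')=s(u)-s(u')$, and similarly $\angle(v,v')=s(v')-s(v)$.
The triangle inequality and \eqref{e_normal} for $(v',u')$ give \eqref{e_normal} for $(v,u)$.

Suppose now that $\delta_n$ avoids $z$.
It bends at most once, so it cannot enter and leave a sector through the same ray.
It therefore lies in a fan, which we index so that $v=\xi_0$ and $u=\xi_r$.
By (F3), $|r|<4N$.
The first leaf of $\delta_n$ is numbered $2N$ and the last is numbered $r$.
If there is no bend, (F2) gives $|r|=2N$, so $\angle(v,u)=2N$ and the parities agree.
If there is a bend, then $v$ is even, $u$ is odd, and $|r|=2N\pm1$.
Cycles have at least $4N$ edges, so $\angle(v,u)\geq2N-1$, as required.
\end{proof}

\begin{prop}
\label{p_paths}
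Any two points $x,y$ are joined by a unique normal path $\gamma_{xy}$.
Parametrize it by length, and make it constant after its end.
There is $\kappa'$ such that, for all $x,y,x',y'$ and $t$,
$$d(\gamma_{xy}(t),\gamma_{x'y'}(t))\leq\kappa'\,(d(x,x')+d(y,y')).$$
\end{prop}

\begin{proof}
Move a point along the geodesic from $x$ to $y$.
As long as it is reached by a normal path, Lemmas \ref{l_unique} and \ref{l_open} show that the length of this path is a $\kappa$-Lipschitz function of the parameter.
Lemmas \ref{l_open} and \ref{l_closed} then show that $y$ is reached.

Applying Lemma \ref{l_open} along geodesics, we see that the length $\ell(x,y)$ of $\gamma_{xy}$ is $\kappa$-Lipschitz in $y$, and so is its image for the Hausdorff distance.
By reversal, the same holds in $x$.
Let $\Delta=d(x,x')+d(y,y')$ and $t\leq\ell(x,y)$.
The point $z=\gamma_{xy}(t)$ is within $\kappa\Delta$ of a point $z'$ of $\gamma_{x'y'}$.
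Subpaths of normal paths are normal, so $t=\ell(x,z)$, and $z'$ is reached at time $\ell(x',z')$.
These times differ by at most $\kappa(1+\kappa)\Delta$.
Together with $|\ell(x,y)-\ell(x',y')|\leq\kappa\Delta$, this gives the estimate.
\end{proof}

\subsection{Regularity}

\begin{proof}[Proof of Theorem \ref{t_bi}]
Call a leaf \emph{integral} if it lies in an edge of $X$, or if its exponent, measured from a vertex of its triangle, is an integer.
The choice of vertex does not matter, since exponents are integers on the sides.
A leaf through a vertex is integral, and by \eqref{e_p} a straight continuation of an integral leaf across an edge is integral.
Between consecutive vertices, a normal path has at most two straight parts, each containing a vertex.
So a normal path between vertices consists of integral leaves.

Each triangle contains finitely many maximal integral leaves, which meet at points with rational barycentric coordinates.
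The union of all integral leaves is thus a locally finite graph $\Gamma$ with rational edge lengths, on which $G$ acts properly and cocompactly.
Subdivide it so that all edges have the same length.
Normal paths between vertices of $X$ are then the edge paths of $\Gamma$ in which any two consecutive edges satisfy \eqref{e_normal}.

We conclude by the usual coding, as in \cite{Swi}.
Fix a vertex $o$ of $X$ and a finite set $E$ of orbit representatives of oriented edges of $\Gamma$.
The letters are the following triples, with $e,e'\in E$ and $h\in G$:
\begin{itemize}
\item $(e,h,e')$, where $e$ followed by $he'$ is a normal path;
\item $(*,h,e)$, where $he$ starts at $o$, and $(e,h,*)$, where $e$ ends at $ho$;
\item $(*,h,*)$, where $ho=o$.
\end{itemize}
There are finitely many, by properness, and each represents its middle entry.
Let $L$ consist of the words that begin and end with the symbol $*$, and in which the third entry of each letter but the last lies in $E$ and equals the first entry of the next.
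This language is regular.

A word of $L$ representing $g$ describes the normal path from $o$ to $go$.
Conversely, if that path has edges $g_1e_1,\dots,g_ne_n$, then
$$(*,g_1,e_1)\,(e_1,g_1^{-1}g_2,e_2)\cdots(e_n,g_n^{-1}g,*)$$
belongs to $L$ and represents $g$; if $go=o$, we use $(*,g,*)$.
The prefix of length $i$ sends $o$ uniformly close to the $i$-th edge of the path.
Normal paths are $G$-equivariant, so Proposition \ref{p_paths} shows that $L$ is a biautomatic structure.
\end{proof}

Rational angles are not necessary for biautomaticity, as a torus glued from an arbitrary parallelogram shows.
What Section \ref{s_infinite} uses is the recurrence of flat patches in arbitrarily many orientations at all large scales.
We do not know whether every two-dimensional CAT(0) group without such recurrence is biautomatic.

\begin{thebibliography}{ECH+92}

\bibitem[AP98]{AP} J.~Anderson and I.~Putnam. Topological invariants for substitution tilings and their associated $C^*$-algebras. \emph{Ergodic Theory Dynam. Systems} 18, 1998.

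\bibitem[Bar25]{Bar} G.~Bartlett. The conjugacy problem in $\mathrm{Out}(F_m)$ when the polynomial restrictions are non-growing. arXiv:2507.13050, 2025.

\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[ECH+92]{ECH} D.~Epstein, J.~Cannon, D.~Holt, S.~Levy, M.~Paterson and W.~Thurston. \emph{Word processing in groups}. Jones and Bartlett, 1992.

\bibitem[EG92]{EG} L.~Evans and R.~Gariepy. \emph{Measure theory and fine properties of functions}. CRC Press, 1992.

\bibitem[FHT11]{FHT} B.~Farb, C.~Hruska and A.~Thomas. Problems on automorphism groups of nonpositively curved polyhedral complexes and their lattices. In \emph{Geometry, rigidity, and group actions}. University of Chicago Press, 2011.

\bibitem[Goo98]{Goo} C.~Goodman-Strauss. Matching rules and substitution tilings. \emph{Ann. of Math.} 147, 1998.

\bibitem[GS90]{GS1} S.~Gersten and H.~Short. Small cancellation theory and automatic groups. \emph{Invent. Math.} 102, 1990.

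\bibitem[GS91]{GS2} S.~Gersten and H.~Short. Small cancellation theory and automatic groups, II. \emph{Invent. Math.} 105, 1991.

\bibitem[HV22]{HV} S.~Hughes and M.~Valiunas. Commensurating HNN-extensions: hierarchical hyperbolicity and biautomaticity. arXiv:2203.11996, 2022.

\bibitem[J\'S06]{JS} T.~Januszkiewicz and J.~\'Swi\k{a}tkowski. Simplicial nonpositive curvature. \emph{Publ. Math. IH\'ES} 104, 2006.

\bibitem[Kan24]{Kan} M.~Kandybo. On the biautomaticity of CAT(0) triangle-square groups. Preprint, 2024.

\bibitem[KP99]{KP} J.~Kari and P.~Papasoglu. Deterministic aperiodic tile sets. \emph{Geom. Funct. Anal.} 9, 1999.

\bibitem[LM12]{LMc} R.~Levitt and J.~McCammond. Triangles, squares and geodesics. \emph{Internat. J. Algebra Comput.} 22, 2012.

\bibitem[LM21]{LM} I.~Leary and A.~Minasyan. Commensurating HNN extensions: nonpositive curvature and biautomaticity. \emph{Geom. Topol.} 25, 2021.

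\bibitem[LO12]{LO} B.~Le~Gloannec and N.~Ollinger. Substitutions and strongly deterministic tilesets. In \emph{How the world computes (CiE 2012)}. Springer, 2012.

\bibitem[MOP22]{MOP} Z.~Munro, D.~Osajda and P.~Przytycki. 2-dimensional Coxeter groups are biautomatic. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 152, 2022.

\bibitem[Nos00]{Nos} G.~Noskov. Combing Euclidean buildings. \emph{Geom. Topol.} 4, 2000.

\bibitem[NR98]{NR} G.~Niblo and L.~Reeves. The geometry of cube complexes and the complexity of their fundamental groups. \emph{Topology} 37, 1998.

\bibitem[NS92]{NS} W.~Neumann and M.~Shapiro. Equivalent automatic structures and their boundaries. \emph{Internat. J. Algebra Comput.} 2, 1992.

\bibitem[Rad94]{Rad} C.~Radin. The pinwheel tilings of the plane. \emph{Ann. of Math.} 139, 1994.

\bibitem[\'Swi06]{Swi} J.~\'Swi\k{a}tkowski. Regular path systems and (bi)automatic groups. \emph{Geom. Dedicata} 118, 2006.

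\end{thebibliography}

\end{document}
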